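\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{notation}{Notation}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\Conf}{\mathrm{Conf}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Spec}{Spec}

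\title[Moduli spaces with arbitrary singularities]{Moduli spaces of projective schemes and curves with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a fixed $d\geq 1$, we study the moduli stack of all complex projective schemes of dimension $d$, with no polarization and no restriction on the singularities. We prove that the derived direct image of the structure sheaf is a homotopy equivalence from this stack to $\Z\times BU$. We also prove that the stack of all connected reduced curves of genus $g$ with $n$ marked points has the homotopy type of $BU(g)\times BU(1)^n$, for every $g$ and $n$. These are analogues of the Madsen--Weiss theorem for singular objects, and they hold without stabilization or group completion.
\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

Fix an integer $d\geq 1$. All schemes are over $\C$. A \emph{family} over an affine scheme $S$ of finite type is a flat proper morphism of schemes $\pi:X\to S$ which is projective Zariski locally on $S$. We consider three moduli problems.
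\begin{enumerate}
\item[i.] $\F_d$ classifies families whose fibres have dimension $d$. The fibres may be reducible, disconnected or non-reduced, and no polarization is chosen.
\item[ii.] $\F_d^{CM}\subset\F_d$ classifies families whose fibres are Cohen--Macaulay of pure dimension $d$.
\item[iii.] $\U_{g,n}$ is the algebraic stack of connected reduced proper curves of arithmetic genus $g$ with $n$ distinct smooth marked points. No stability condition is imposed.
\end{enumerate}
Each of these has a homotopy type, written $|-|$, whose cohomology is the ring of characteristic classes of the corresponding families. The stack associated to $\F_1$ is the one-dimensional part of the stack of all curves of \cite{St}.

The model for our results is the theory of cobordism categories. Galatius, Madsen, Tillmann and Weiss \cite{GMTW} proved that
$$B\mathbf{Cob}_{k}\simeq\Omega^{\infty-1}\mathsf{MT}(k).$$
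Its version for oriented surfaces, together with Harer's stability theorem, yields the Madsen--Weiss theorem \cite{MW} and Mumford's conjecture: the stable rational cohomology of the moduli space $\mathcal M_g$ of smooth curves is $\Q[\kappa_1,\kappa_2,\dots]$. Perlmutter \cite{Pe} extended the theorem of \cite{GMTW} to manifolds with Baas--Sullivan singularities modeled on a closed manifold $P$. The effect of the singularity is to replace $\mathsf{MT}(k)$ by the cofibre of a map determined by $P$. At the level of bordism groups this process can be carried very far: by Baas \cite{Ba}, a suitable sequence of singularities turns complex bordism into connective $K$-theory, where only the Todd genus survives.

The theorem of \cite{Pe} describes a cobordism category, and not the moduli spaces of closed singular objects. In this paper we determine such moduli spaces. We do so in the algebraic setting of Mumford's conjecture, and we allow all singularities at once.

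The case of dimension zero is due to Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{HJNTY}. They proved that the stack of finite flat schemes of degree $r$ is $\A^1$-equivalent to $BGL_{r-1}$, and that group completion gives algebraic $K$-theory. In positive dimension we know only of results on connectedness. Hartshorne \cite{Ht} proved that each Hilbert scheme of projective space is connected. Bozlee \cite{Bo1,Bo2} proved that $\U_{g,n}$ is connected, which is not obvious since many curves cannot be smoothed \cite{Pi}.

For a family $\pi:X\to S$ the complex $R\pi_*\OO_X$ is perfect, and its class in $K$-theory defines a map
$$\chi:|\F_d|\longrightarrow\Z\times BU .$$
On path components this is the Euler characteristic $\chi(\OO_X)$, which for smooth $X$ is the Todd genus.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $d\geq1$, the map $\chi$ induces weak homotopy equivalences
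$$|\F_d|\simeq\Z\times BU\qquad\text{and}\qquad|\F_d^{CM}|\simeq\Z\times BU.$$
\end{theorem}

Taking path components and cohomology gives the following.

\begin{corollary}
Two projective schemes of dimension $d\geq1$ are joined by a chain of families over connected bases if and only if they have the same $\chi(\OO)$. For each value of $\chi(\OO)$, the ring of integral characteristic classes of families is the polynomial ring on the Chern classes of $R\pi_*\OO_X$. Both statements remain true if all fibres are required to be Cohen--Macaulay of pure dimension $d$.
\end{corollary}

The proof of Theorem \ref{thm:main} makes essential use of nilpotents. For reduced curves we give a different argument, and the answer now depends on the genus. The stack $\U_{g,n}$ carries the rank $g$ bundle $R^1\pi_*\OO$ and the tangent lines at the marked points. As usual, $\lambda_i$ and $\psi_j$ denote the Chern classes of their duals.

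\begin{theorem}\label{thm:curves}
For all $g,n\geq0$ these bundles induce a weak homotopy equivalence
$$|\U_{g,n}|\simeq BU(g)\times BU(1)^n .$$
In particular $H^*(\U_{g,n};\Z)=\Z[\lambda_1,\dots,\lambda_g,\psi_1,\dots,\psi_n]$.
\end{theorem}

This contrasts with the stack of stable curves, which has much more homology \cite{EG}. On $\mathcal M_g$ the $\lambda$-classes generate the same rational subring as the odd $\kappa$-classes \cite{Mu}, and the $\kappa$-classes are algebraically independent in a stable range \cite{Mi}. We obtain:

\begin{corollary}
For $g\geq2$, a class in $H^*(\mathcal M_g;\Q)$ extends to all connected reduced curves of genus $g$ if and only if it is a polynomial in $\kappa_1,\kappa_3,\kappa_5,\dots$. For $i\geq 1$ and $g\gg i$ the class $\kappa_{2i}$ does not extend.
\end{corollary}

The geometric input for Theorem \ref{thm:curves} is Polishchuk's description \cite{Po} of curves marked with an ample nonspecial divisor. We do not determine the homotopy type of the stack of reduced varieties of dimension $d\geq2$.

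\subsection{Outline of Paper}
Section \ref{sec:presheaves} sets up the moduli presheaves and the degenerations used throughout. In Section \ref{sec:gp} we prove Theorem \ref{thm:main} after group completion, and in Section \ref{sec:main} we show that the group completion has no effect. Section \ref{sec:curves} proves Theorem \ref{thm:curves}. Each of these three sections rests on one geometric claim. The claims are proved in Sections \ref{sec:moving}, \ref{sec:split} and \ref{sec:discs}.

\section{Moduli Presheaves}\label{sec:presheaves}

\subsection{A recollection from \cite{Bl} of topological realization}
A \emph{presheaf} is a presheaf of spaces on the category of affine $\C$-schemes of finite type. Groupoids are regarded as spaces, and all colimits and fibres are homotopical. The \emph{realization} of a presheaf $\mathcal G$ is
$$|\mathcal G|=\hocolim_{S\to\mathcal G}S(\C).$$
We use the following facts; see \cite[Section 3]{Bl}, \cite{DI} and \cite{Si}.
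\begin{enumerate}
\item[i.] Realization preserves colimits and finite products. Hence it commutes with the group completion $(-)^\gp$ of $E_\infty$-monoids.
\item[ii.] A \emph{local equivalence}, meaning a map that is an equivalence on stalks at the henselizations of closed points, realizes to an equivalence.
\item[iii.] An algebraic space of finite type realizes to its space of complex points, and an algebraic stack realizes to its usual homotopy type.
\end{enumerate}
By i., $\A^1$-homotopic maps realize to homotopic maps. We will need this with extra structure. Put $\mathcal G^{\A^1}(S)=\mathcal G(S\times\A^1)$. The constant map $\mathcal G\to\mathcal G^{\A^1}$ is an $\A^1$-homotopy equivalence, and the evaluations at $0$ and $1$ are both left inverse to it. All of this is natural in $\mathcal G$. Therefore a symmetric monoidal $\A^1$-homotopy realizes to a homotopy of $E_\infty$-maps, and likewise for maps of pairs.

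We write $\|-\|$ for the homotopy colimit of a simplicial or semi-simplicial object.

\subsection{The presheaf $\F(Y)$}
The two assertions of Theorem \ref{thm:main} are proved together. We refer to them as the \emph{general case} and the \emph{Cohen--Macaulay case}, and write $\F_d$ in both.

\begin{defn}
A coherent sheaf on a family over $S$ is \emph{allowed} if it is flat over $S$ and its fibres have support of dimension at most $d$. In the Cohen--Macaulay case we also require each fibre to have depth $d$ at every closed point of its support. A family is allowed if its structure sheaf is.
\end{defn}

Allowed sheaves are closed under extensions, kernels of surjections and finite direct images. A finite flat cover of an allowed family is allowed.

\begin{defn}
For a smooth projective variety $Y$, let $\F(Y)(S)$ be the groupoid of allowed families $\pi:X\to S$, possibly empty, with a morphism $f:X\to Y$. We write $\F=\F(\mathrm{pt})$.
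\end{defn}

Disjoint union makes $|\F(Y)|$ an $E_\infty$-monoid. Fibre dimension is locally constant in a family, so $|\F_d|$ is a union of path components of $|\F|$.

Let $K_Y(S)$ be the connective algebraic $K$-theory space of perfect complexes on $Y\times S$, and put $K=K_{\mathrm{pt}}$. Since $X$ is flat over $S$ and $Y$ is smooth, $R(f,\pi)_*\OO_X$ is perfect and commutes with base change in $S$. This gives an $E_\infty$-map
$$\chi:\F(Y)\longrightarrow K_Y .$$
For affine $S$, the space $K(S)$ is the group completion of the groupoid of vector bundles. Hence
$$|K|\simeq\Big(\bigsqcup_rBU(r)\Big)^\gp\simeq\Z\times BU.$$

\subsection{Square-zero degenerations}
\begin{notation}
For a coherent sheaf $\E$ on $X$, we put $X[\E]=\Spec_X(\OO_X\oplus\E)$ with $\E^2=0$. We write $X_0\sim X_1$ if $X_0$ and $X_1$ are joined by a chain of families over $S\times\A^1$.
\end{notation}

The following degenerations are those used for finite schemes in \cite{HJNTY}.

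\begin{lemma}\label{lem:rees}
Let $X$ be an allowed family.
\begin{enumerate}
\item[i.] If $0\to\E'\to\E\to\E''\to0$ is an exact sequence of allowed sheaves on $X$, then $X[\E]\sim X[\E'\oplus\E'']$.
\item[ii.] If $q:X'\to X$ is finite and $\OO_X\to q_*\OO_{X'}$ is injective with allowed cokernel $\E$, then $X'\sim X[\E]$.
\item[iii.] If $q:X'\to X$ is finite and $X'$ is allowed, then $X\sqcup X'\sim X[q_*\OO_{X'}]$.
\end{enumerate}
In each case the homotopy is a single allowed family, finite over $X\times\A^1$. It is natural in the data and commutes with base change in $S$.
\end{lemma}

\begin{proof}
For i., use the sheaf $\E'[t]+t\E[t]\subset\E[t]$ on $X\times\A^1$. It is an extension of $t\E''[t]$ by $\E'[t]$, so it is allowed. Its fibres at $t=1$ and $t=0$ are $\E$ and $\E'\oplus\E''$. For ii., use in the same way the algebra $\OO_X[t]+t\,q_*\OO_{X'}[t]$. Part iii. is ii. applied to $X\sqcup X'\to X$.
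\end{proof}

\section{The Group Completion}\label{sec:gp}

The goal of this section is the following result.

\begin{theorem}\label{thm:gp}
The map $\chi:|\F|^\gp\to|K|$ is an equivalence.
\end{theorem}

The idea is that every family is, virtually, a finite cover of a fixed variety. From now on $Y=(\PP^1)^d$, and $f_1,\dots,f_d$ are the coordinates of $f:X\to Y$.

\begin{defn}
For $0\leq i\leq d$, let $\F^i(Y)\subset\F(Y)$ consist of the pairs $(X,f)$ for which all fibres of
$$(f_1,\dots,f_i,\pi):X\longrightarrow(\PP^1)^i\times S$$
have dimension at most $d-i$.
\end{defn}

These form a decreasing chain of submonoids. We have $\F^0(Y)=\F(Y)$, while $\F^d(Y)$ consists of the allowed families that are finite over $Y\times S$.

\begin{lemma}\label{lem:finite}
The map $\chi:|\F^d(Y)|^\gp\to|K_Y|$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\mathbf C(S)$ be the groupoid of allowed sheaves on $Y\times S$. Following \cite{HJNTY}, consider
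$$\eta:\F^d(Y)\to\mathbf C,\quad X\mapsto(f,\pi)_*\OO_X,\qquad\quad\alpha:\mathbf C\to\F^d(Y),\quad\E\mapsto(Y\times S)[\E].$$
The composite $\eta\alpha$ is addition of $\OO$. By Lemma \ref{lem:rees} iii., the composite $\alpha\eta$ is homotopic to addition of $Y$. So the monoid map $\eta$ induces isomorphisms on $\pi_0$ and on homology rings once $Y$ and $\OO$ are inverted. The homology of a group completion is the localization of the homology at $\pi_0$. Thus $|\eta|^\gp$ is a homology equivalence of grouplike $H$-spaces, and hence an equivalence.

It remains to see that $|\mathbf C|^\gp\simeq|K_Y|$; compare the treatment of perfect complexes in \cite{Bl}. Vector bundles on $Y\times S$ are allowed, and every allowed sheaf has a finite resolution by them. By the resolution theorem, $BK_Y\simeq\|\mathbf S_\bullet\|$, where $\mathbf S_r$ classifies allowed sheaves with an $r$-step filtration whose quotients are allowed. Direct sum maps the bar construction of $\mathbf C$ to $\mathbf S_\bullet$. In degree $r$ this map $\mathbf C^r\to\mathbf S_r$ is an $\A^1$-homotopy equivalence: the inverse is the associated graded, and the homotopy is the Rees module of the filtration. Hence $B|\mathbf C|\simeq B|K_Y|$.
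\end{proof}

The next statement is proved in Section \ref{sec:moving}.

\begin{claim}\label{claim:moving}
For $0\leq i<d$, the inclusion induces an equivalence $|\F^{i+1}(Y)|^\gp\to|\F^i(Y)|^\gp$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{thm:gp}]
By Lemma \ref{lem:finite} and Claim \ref{claim:moving}, the map $\chi:|\F(Y)|^\gp\to|K_Y|$ is an equivalence. Choose a point $y\in Y$. Equipping a family with the constant map to $y$, and then forgetting the map, exhibits $\F$ as a retract of $\F(Y)$. The functors $y_*$ and $R\Gamma(Y,-)$ exhibit $K$ as a retract of $K_Y$, compatibly with $\chi$. A retract of an equivalence is an equivalence.
\end{proof}

\section{The Main Theorem}\label{sec:main}

Write $M=|\F|$, $A=|\F_d|$ and $B=\Z\times BU$. Let $\tau$ denote addition of $\PP^d$, which maps $M$ into $A$.

\subsection{The telescope}
\begin{lemma}\label{lem:tel}
The map $\hocolim(A\xrightarrow{\tau}A\xrightarrow{\tau}\cdots)\to M^\gp$ is an equivalence.
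\end{lemma}

\begin{proof}
The telescope is the same as that of $M$. By \cite[Proposition 5.1]{BEHKSY}, it is the localization of $M$ at $\PP^d$, provided the cyclic permutation of three copies of $\PP^d$ is a null-homotopic loop in $M$. This loop comes from the stack of finite flat schemes of degree $3$ under $Z\mapsto Z\times\PP^d$. That stack realizes to $BU(2)$ by \cite[Theorem 2.1]{HJNTY}, so the loop is null-homotopic.

It remains to show that every $X\in\pi_0M$ is a summand of a multiple of $\PP^d$. Choose a finite map $X\to\PP^d$ and let $\E$ be the direct image of $\OO_X$. There are exact sequences of allowed sheaves on $\PP^d$,
$$0\to\E_1\to\OO(-m)^a\to\E\to0,\qquad0\to\OO(-m)^a\to\OO^c\to\E_2\to0 .$$
By Lemma \ref{lem:rees},
$$\PP^d\sqcup X\sqcup\PP^d[\E_1\oplus\E_2]\sim\PP^d[\E\oplus\OO\oplus\E_1\oplus\E_2]\sim\PP^d[\OO^{c+1}],$$
and the last scheme is homotopic to $c+2$ disjoint copies of $\PP^d$.
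\end{proof}

\subsection{Removing the stabilization}
\begin{defn}
Let $\W_p$ classify families $X\to S$ in $\F_d$ with an ordered list of $p+1$ disjoint open and closed embeddings $\PP^d\times S\to X$, whose complement is again in $\F_d$. Forgetting embeddings makes $\W_\bullet$ a semi-simplicial presheaf augmented over $\F_d$.
\end{defn}

Passing to the complement identifies $|\W_p|$ with $A$, and the augmentation with $\tau^{p+1}$. The following is proved in Section \ref{sec:split}. It is the only place where $d\geq1$ is needed.

\begin{claim}\label{claim:split}
\leavevmode
\begin{enumerate}
\item[i.] There is a point $V\in A$ with $\PP^d\sim V\sqcup\PP^d\sqcup\PP^d$.
\item[ii.] The augmentation $\big\||\W_\bullet|\big\|\to A$ has a section up to homotopy.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $b\in\Z$, let $\Phi_b$ be the homotopy fibre of $\chi:A\to B$ over the base point of the $b$-th component. We must show that each $\Phi_b$ is weakly contractible. It is nonempty, because $\chi(\OO_{\PP^d})=1$ and $\chi(\OO_V)=-1$.

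We first show that $\tau:\Phi_{b-1}\to\Phi_b$ sends every map $u:L\to\Phi_{b-1}$ from a finite complex to a null-homotopic map. By Theorem \ref{thm:gp} and Lemma \ref{lem:tel}, the telescope of $\Phi_{b-1}\to\Phi_b\to\cdots$ is contractible. So $\tau^{j+1}u$ is null-homotopic for some $j$. Addition of any $x\in M$ covers a translation of $B$, and so induces a map between homotopy fibres. Up to an equivalence of the target, this map depends only on the component of $x$. By Claim \ref{claim:split} i.,
$$[\PP^d]=(j+1)[\PP^d]+j[V]\quad\text{in }\pi_0M.$$
Thus $\tau$ factors through $\tau^{j+1}$ on homotopy fibres, and $\tau u$ is null-homotopic.

Now let $k\geq0$ and suppose that all the $\Phi_b$ are $(k-1)$-connected. Fix $b$, and let $\Psi_p\simeq\Phi_{b-p-1}$ be the corresponding homotopy fibre of $|\W_p|\to B$. Consider
\begin{equation}\label{eq:psi}
\Psi_0\longrightarrow\|\Psi_\bullet\|\longrightarrow\Phi_b .
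\end{equation}
The composite is $\tau$. The second map has a section by Claim \ref{claim:split} ii. There are three cases.

If $k=0$, both maps are onto on $\pi_0$ and the composite is constant on $\pi_0$. So $\Phi_b$ is connected.

If $k=1$, all the $\Psi_p$ are connected. By van Kampen's theorem, the quotient of $\pi_1\|\Psi_\bullet\|$ by the normal closure of the image of $\pi_1\Psi_0$ has one generator $t$, coming from $\Psi_1$, and $\Psi_2$ imposes the relation $t^2=t$. So the image of $\pi_1\Psi_0$ normally generates $\pi_1\Phi_b$. This image is trivial.

If $k\geq2$, consider the spectral sequence $H_q(\Psi_p)\Rightarrow H_{p+q}\|\Psi_\bullet\|$. The row $q=0$ computes the homology of a point, and the rows $0<q<k$ vanish. So both maps in (\ref{eq:psi}) are onto on $H_k$. The composite is zero on $H_k$, so $\pi_k\Phi_b\cong H_k\Phi_b=0$.

In each case $\Phi_b$ is $k$-connected, and the theorem follows by induction.
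\end{proof}

An induction of a similar kind occurs in the stability arguments of \cite{GRW2}.

\section{Reduced Curves}\label{sec:curves}

Let $\widetilde\U_{g,n}\to\U_{g,n}$ be the $\mathbb G_m^n$-torsor of nonzero tangent vectors $v_1,\dots,v_n$ at the marked points $p_1,\dots,p_n$. Its realization is the homotopy fibre of $|\U_{g,n}|\to BU(1)^n$. So for Theorem \ref{thm:curves} it suffices to prove that $R^1\pi_*\OO$ induces an equivalence $|\widetilde\U_{g,n}|\to BU(g)$.

\subsection{A recollection from \cite{Po} of nonspecial divisors}
Let $\widetilde\U^{ns}_{g,k}\subset\widetilde\U_{g,k}$ be the open substack where $\OO(p_1+\dots+p_k)$ is ample and has vanishing $H^1$. On it the connecting homomorphism
$$\C^k\cong H^0(C,\OO(p_1+\dots+p_k)/\OO)\longrightarrow H^1(C,\OO)$$
is onto. This defines a map to the Grassmannian of $g$-dimensional quotients of $\C^k$.

\begin{theorem}[Polishchuk {\cite[Theorem 1.2.2]{Po}}]\label{thm:po}
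Let $k\geq\max(g,2)$. Then $\widetilde\U^{ns}_{g,k}$ is a scheme, affine and of finite type over the Grassmannian. The action of $\mathbb G_m$ rescaling all tangent vectors has non-negative weights on its relative coordinate ring, and the fixed locus is a section.
\end{theorem}

The action therefore contracts $\widetilde\U^{ns}_{g,k}$ onto the Grassmannian, and
\begin{equation}\label{eq:conn}
R^1\pi_*\OO:|\widetilde\U^{ns}_{g,k}|\longrightarrow BU(g)\quad\text{is $(2(k-g)+1)$-connected.}
\end{equation}

We want to eliminate the additional marked points. Forgetting a point destroys ampleness, so we cannot use the usual simplicial resolution. Instead we let points split into nearby points, which preserves both conditions.

\subsection{A resolution by discs}
Fix $n$ and an integer $N>n$. Let $\DD\subset\C$ be the closed unit disc, and write $k\DD=\{1,\dots,k\}\times\DD$. All embeddings of discs are smooth and preserve orientation.

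\begin{defn}
The topological category $\D$ has as objects the integers $k\geq N$. A morphism $k\to l$ is an embedding $k\DD\to l\DD$ whose image meets every component and which, for $i\leq n$, fixes the point $(i,0)$ and the positive real tangent direction there.
\end{defn}

Let $\Sigma\to S$ be either the map on complex points of the smooth locus of a family of curves, or an oriented surface mapping to a point. Suppose given $n$ disjoint sections $p_i$ with nonzero vertical tangent vectors $v_i$.

\begin{defn}\label{def:adm}
A \emph{notion of admissibility} is a collection of finite subsets of the fibres $\Sigma_s$ such that:
\begin{enumerate}
\item[i.] an admissible set contains every $p_i(s)$, has at least $N$ elements, and meets every component of $\Sigma_s$;
\item[ii.] every fibre contains an admissible set, and a finite set containing an admissible set is admissible;
\item[iii.] for each $k$, admissibility of $\{p_1(s),\dots,p_n(s),q_{n+1},\dots,q_k\}$ is an open condition on configurations of $k$ distinct points.
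\end{enumerate}
\end{defn}

Let $\Conf_k$ be the space of admissible configurations as in iii., with a nonzero tangent vector at each $q_j$. Let $E_k$ be the space of pairs $(s,e)$, where $e:k\DD\to\Sigma_s$ is an embedding subject to two conditions. First, for $i\leq n$ it sends $(i,0)$ to $p_i(s)$ and the positive real direction to that of $v_i$. Second, the set
$$\{p_1(s),\dots,p_n(s),e(n+1,z_{n+1}),\dots,e(k,z_k)\}$$
is admissible for all $z_j\in\DD$. Morphisms of $\D$ meet every component, so by ii. precomposition makes $E_\bullet$ a contravariant functor on $\D$. We prove the following in Section \ref{sec:discs}.

\begin{claim}\label{claim:discs}
\leavevmode
\begin{enumerate}
\item[i.] Evaluation at the centres of the discs is a weak equivalence $E_k\to\Conf_k$.
\item[ii.] The map $\hocolim_{\D^{op}}E_\bullet\to S$ is a weak equivalence.
\end{enumerate}
\end{claim}

These constructions commute with pullback in $S$. Given a stack $\mathcal Y$ of curves with a notion of admissibility, we may therefore take the homotopy colimit over all $S\to\mathcal Y$. We obtain a functor $E_\bullet(\mathcal Y)$ on $\D^{op}$ with
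\begin{equation}\label{eq:res}
\hocolim_{\D^{op}}E_\bullet(\mathcal Y)\simeq|\mathcal Y|,
\end{equation}
and $E_k(\mathcal Y)$ is the realization of the stack of curves in $\mathcal Y$ with a point of $\Conf_k$.

\begin{lemma}\label{lem:BD}
The classifying space $B\D$ is weakly contractible.
\end{lemma}

\begin{proof}
In this proof a set is admissible if it contains the $p_i$ and has at least $N$ elements. First take $\Sigma=\C$ over a point. Each $E_k$ is connected, so $\hocolim E_\bullet\to B\D$ is bijective on $\pi_0$ and onto on $\pi_1$. The source is contractible, so $B\D$ is simply connected.

Next let $\mathcal Y$ be the stack of smooth curves of genus $h\geq2$ with $n$ marked points and tangent vectors. Let $\Gamma_{h,k}$ be the mapping class group of genus $h$ with $k$ boundary circles. Then $E_k(\mathcal Y)\to|\mathcal Y|$ is the map $B\Gamma_{h,k}\to B\Gamma_{h,n}$ given by capping off boundary circles. By Harer's stability theorem \cite{Ha}, in the form of \cite[Theorems 1.1 and 1.2]{Wa}, it is a homology isomorphism in a range that is independent of $k$ and tends to infinity with $h$. The same then holds for
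$$\hocolim_{\D^{op}}E_\bullet(\mathcal Y)\longrightarrow B\D\times|\mathcal Y| .$$
By (\ref{eq:res}), the composite of this map with the projection to $|\mathcal Y|$ is an equivalence. So the reduced homology of $B\D$ vanishes in the stable range. Since $h$ is arbitrary, $B\D$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Take $\mathcal Y=\widetilde\U_{g,n}$ and $N>\max(n,g+1)$. Call a finite set $T$ of smooth points of a curve $C$ admissible if it contains the $p_i$, has at least $N$ elements, and $\OO(T)$ is ample with $H^1(C,\OO(T))=0$.

Ampleness means that $T$ meets every irreducible component of $C$, or equivalently every connected component of the smooth locus. Ampleness and the vanishing of $H^1$ are open in families and persist when $T$ is enlarged. Both hold once $T$ has enough points on each component. So Definition \ref{def:adm} is satisfied, and
$$E_k(\mathcal Y)\simeq|\widetilde\U^{ns}_{g,k}| .$$
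By (\ref{eq:conn}), the composites $E_k(\mathcal Y)\to|\mathcal Y|\to BU(g)$ are $(2(N-g)+1)$-connected for all $k\geq N$. Homotopy colimits preserve the connectivity of maps. Using (\ref{eq:res}) and Lemma \ref{lem:BD}, we find that
$$|\widetilde\U_{g,n}|\simeq\hocolim_{\D^{op}}E_\bullet(\mathcal Y)\longrightarrow B\D\times BU(g)\simeq BU(g)$$
is $(2(N-g)+1)$-connected. This map is classified by $R^1\pi_*\OO$ and does not depend on $N$, so it is an equivalence.
\end{proof}

\section{The Moving Lemma}\label{sec:moving}

Here we prove Claim \ref{claim:moving}. The method of adding a divisor and then moving the sum goes back to Chow. Its use on whole spaces of cycles is due to Lawson and Friedlander \cite{La,FL}. We have to carry it out for schemes, and with no ambient projective space.

Fix $i<d$ and put $m=d-i\geq1$. An object of $\F^i(Y)$ is \emph{good} if it lies in $\F^{i+1}(Y)$.

\subsection{Auxiliary polarizations}
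Let $\N_p$ classify objects $(X,f)$ of $\F^i(Y)$ together with $p+1$ finite $S$-morphisms $\iota_0,\dots,\iota_p:X\to\PP^d\times S$. Let $\N'_p\subset\N_p$ consist of the good objects.

Such finite morphisms exist locally on $S$. Indeed, a high power of an ample line bundle has $d+1$ sections without common zero on a given fibre, and these extend to a neighbourhood. So the maps from the \v Cech nerves
$$\|\N_\bullet\|\to\F^i(Y),\qquad\|\N'_\bullet\|\to\F^{i+1}(Y)$$
are local equivalences. Each level is a monoid under disjoint union, and group completion commutes with $\|-\|$. It therefore suffices to treat a single level, which we denote by $\N'\subset\N$. Regard the group completions as connective spectra and put
$$Q=\operatorname{Cofibre}\big(|\N'|^\gp\to|\N|^\gp\big).$$
We must show that $Q\simeq0$.

Let $\alpha$ be a finite set of objects of $\N$, over various bases. Let $\N_\alpha\subset\N$ be the full subpresheaf of finite disjoint unions of base changes of these objects. Put $\N'_\alpha=\N_\alpha\cap\N'$, and let $Q_\alpha$ be the corresponding cofibre. Then $Q$ is the filtered colimit of the $Q_\alpha$. It is enough to prove that each map $Q_\alpha\to Q$ is null-homotopic.

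\subsection{Correspondences}
Put $T=\PP^d\times\PP^1$. Every object $X$ of $\N$ maps to $T$ by $(\iota_0,f_{i+1})$, and this map is finite on the fibres of $\pi$.

A \emph{correspondence} is a finite flat $T$-scheme $C$ with a morphism $C\to\PP^1$. It defines a symmetric monoidal functor
$$\N\longrightarrow\N,\qquad X\longmapsto C_X=X\times_TC .$$
The new coordinate $f_{i+1}$ on $C_X$ is given by $C\to\PP^1$. The other $f_j$ and the $\iota_j$ are pulled back from $X$. In the same way, a correspondence over $T\times\A^1$ defines a monoidal $\A^1$-homotopy. The graph $\Delta\subset T\times\PP^1$ of the second projection of $T$ acts as the identity. It is the zero scheme of a section $\gamma$ of $\OO(0,1,1)$.

For sections $s$ of $\OO(a,a,d+1)$ and $s'$ of $\OO(a,a+1,d+2)$ on $T\times\PP^1$, put
$$\Gamma=\{s=0\},\qquad W_t=\{(1-t)\gamma s+ts'=0\}\quad(t\in\A^1).$$
Thus $W_0=\Delta+\Gamma$ as Cartier divisors.

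\begin{lemma}\label{lem:generic}
For $a$ large, the sections $s$ and $s'$ can be chosen so that:
\begin{enumerate}
\item[i.] $\Gamma$ is finite flat over $T$, and $W$ is finite flat over $T\times\A^1$;
\item[ii.] for every $X$ in $\N_\alpha$, the objects $\Gamma_X$ and $(W_t)_X$ for all $t\neq0$ are good.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $s$ general, and then $s'$ general.

For i., we need that the defining section vanishes identically on no line $\{x\}\times\PP^1$. For $s$ this is a condition of codimension $d+2$ at each $x$, and $\dim T=d+1$. For $t\neq0$ it is a condition on $s'$ of codimension $d+3$ at each $(x,t)$, and these pairs form a variety of dimension $d+2$. For $t=0$ the section is $\gamma s$, and no condition is needed.

Goodness is preserved by base change and disjoint union, so for ii. we may assume that $X\to S$ is one of the finitely many objects of $\alpha$. Put $R=(\PP^1)^i\times S$. The fibre of $(W_t)_X$ over a closed point $(r,u)\in R\times\PP^1$ is the zero scheme in $X_r$ of the section $((1-t)\gamma s+ts')(-,u)$. It has dimension $m$ only if this section vanishes on an $m$-dimensional irreducible component of $X_r$.

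Such a component has an infinite image in $T$, because $m\geq1$. The sections of $\OO(a,a+1)$ take independent values at any $a+1$ distinct points of $T$. So for fixed $(r,u,t)$ with $t\neq0$, the bad sections $s'$ form a finite union of affine subspaces of codimension at least $a+1$. The set of bad tuples $(s',r,u,t)$ is closed, by semicontinuity of fibre dimension. If $a+1>\dim R+2$, it does not dominate the space of sections $s'$. The same count applies to $s$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:moving}]
Suppose $X\in\N_\alpha$ is good. Then $(W_0)_X$ is good, since it is the union of $X$ and $\Gamma_X$. Hence so is $C_X$ for any correspondence $C$ that is finite over $W_0\subset T\times\PP^1$. Every such $C$ defines a map of pairs $(\N_\alpha,\N'_\alpha)\to(\N,\N')$, and so a map of spectra $[C]:Q_\alpha\to Q$. Disjoint union of correspondences gives the sum of maps. A family of correspondences finite over $W_0\times\A^1$ gives a homotopy. By Lemma \ref{lem:generic}, the family $W$ also gives a homotopy of maps of pairs, so $[W_0]=[W_1]$.

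Let $J=\OO_\Gamma(-\Delta)$, a line bundle on $\Gamma$. There is an exact sequence
$$0\to J\to\OO_{W_0}\to\OO_\Delta\to0$$
of sheaves that are finite flat over $T$. The constructions of Lemma \ref{lem:rees}, carried out over the base $T$, give
\begin{align*}
W_0\sqcup W_0\sqcup\Gamma&\sim W_0[\OO_{W_0}\oplus\OO_\Gamma]\\
&\sim W_0[\OO_\Delta\oplus J\oplus\OO_\Gamma]\sim W_0\sqcup\Delta\sqcup\Gamma[J].
\end{align*}
All of these homotopies are finite flat over $T\times\A^1$ and finite over $W_0\times\A^1$. Cancelling $[W_0]$ in the group of homotopy classes of maps $Q_\alpha\to Q$, we get
$$[\Delta]=[W_1]+[\Gamma]-\big[\Gamma[J]\big].$$
By Lemma \ref{lem:generic} ii., each correspondence on the right maps all of $\N_\alpha$ into $\N'$. So each term on the right is zero. The left side is the natural map $Q_\alpha\to Q$.
\end{proof}

\section{Splitting Off Projective Spaces}\label{sec:split}

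Here we prove Claim \ref{claim:split}. We construct a deformation, supported at a finite subscheme, that splits off a copy of $\PP^d$. We then perform it at several disjoint places at once, in the manner of the parametrized surgery of \cite{GRW1}.

\subsection{The local move}
\begin{defn}
Let $X\in\F_d(S)$. A \emph{centre} in $X$ is a closed subscheme $Z\subset X$ that is finite over $S$ and is locally cut out by a regular sequence of length $d$. It is equipped with a trivialization of its conormal bundle and with a basis $1,e_1,\dots,e_{r-1}$ of $\OO_Z$ over $\OO_S$, where $r\geq2$.
\end{defn}

Since $X$ and $Z$ are flat over $S$, centres are stable under base change. We attach to a centre three families over $S\times\A^1$.

The first is the deformation to the normal cone, that is, the blow-up of $X\times\A^1$ along $Z\times0$. It is flat over $S\times\A^1$ and commutes with base change. It is a local complete intersection over $X\times\A^1$, so it is allowed. Its fibre at $1$ is $X$. Its fibre $X_1$ at $0$ contains the exceptional divisor $Z\times\PP^d$ as a closed subscheme, with complement $X\smallsetminus Z$.

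Let $V$ be the pushout of
$$S\times\PP^d\longleftarrow Z\times\PP^d\longrightarrow X_1 .$$
It exists as a scheme by \cite[Th\'eor\`eme 5.4]{Fe}, applied locally on $S$. The map $q:X_1\to V$ is finite and surjective, so $V$ is proper over $S$. The basis of $\OO_Z$ gives an exact sequence
\begin{equation}\label{eq:pinch}
0\to\OO_V\to q_*\OO_{X_1}\to\OO_{S\times\PP^d}^{\,r-1}\to0 .
\end{equation}
Hence $\OO_V$ is allowed, and the formation of $V$ commutes with base change.

To see that $V$ is locally projective, shrink $S$ so that $X$ has an ample line bundle $L$ which is trivial on $Z$. For $k\gg0$, the twist of $L^k$ by the ideal of the exceptional divisor is ample on $X_1$, and it restricts to $\OO(1)$ on $Z\times\PP^d$. So it descends to $V$ by \cite[Th\'eor\`eme 2.2]{Fe}. The resulting line bundle is ample because $q$ is finite and surjective.

The second and third families come from Lemma \ref{lem:rees} ii. and iii., applied to (\ref{eq:pinch}). Altogether we obtain
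\begin{equation}\label{eq:move}
X\sim X_1\sim V[\OO_{S\times\PP^d}^{\,r-1}]\sim V\sqcup\bigsqcup_{r-1}(S\times\PP^d).
\end{equation}
Taking $X=\PP^d$ and $Z=\{x_1^3=x_2=\dots=x_d=0\}\subset\A^d$ proves Claim \ref{claim:split} i.

Let $I$ be the presheaf obtained by gluing three affine lines end to end, with initial point $o$ and final point $\omega$. Then $|I|$ is contractible, and (\ref{eq:move}) is a family over $S\times I$. It contains the constant family $X\smallsetminus Z$ as an open subscheme. The construction commutes with restriction to open neighbourhoods of $Z$. At $\omega$ we single out the first of the $r-1$ copies of $\PP^d$.

\subsection{The space of centres}
Let $\mathbf Z_p$ classify families in $\F_d$ with an ordered list of $p+1$ pairwise disjoint centres. This is a semi-simplicial presheaf augmented over $\F_d$.

\begin{lemma}\label{lem:centres}
The map $\|\mathbf Z_\bullet\|\to\F_d$ is a local equivalence.
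\end{lemma}

\begin{proof}
Let $R$ be the henselization of a finite type scheme at a closed point, and let $X$ be a family over $R$ with closed fibre $X_0$. We must show that the semi-simplicial set of lists of disjoint centres in $X$ is contractible. It suffices to find a centre disjoint from any given finite set of centres, since every finite subcomplex then lies in a cone.

The Cohen--Macaulay locus of $X_0$ is dense and open, and $d\geq1$. So there is a closed point $x$, outside the given centres, at which $X_0$ is Cohen--Macaulay of dimension $d$. Choose a system of parameters in the square of the maximal ideal at $x$, and lift it to $t_1,\dots,t_d\in\OO_{X,x}$. This is a regular sequence, and $Z=\Spec\OO_{X,x}/(t_1,\dots,t_d)$ is flat over $R$. As $R$ is henselian, $Z$ is finite over $R$, and hence closed in $X$. Its degree is at least $2$, and the $t_j$ trivialize its conormal bundle. It misses the given centres because it does so in the closed fibre.
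\end{proof}

\begin{proof}[Proof of Claim \ref{claim:split} ii]
Let $Z_0,\dots,Z_p$ be disjoint centres. After performing the move (\ref{eq:move}) at one of them, the others are still centres, so we may perform the moves in turn. This gives a family in $\F_d$ over $S\times I^{p+1}$.

The order of the moves is immaterial. If $\mathcal X_j$ is the family for the single centre $Z_j$, the result is glued from the open subschemes $\mathcal X_j\smallsetminus\bigcup_{k\neq j}Z_k$ along $X\smallsetminus\bigcup_kZ_k$. This description gives maps
$$h_p:\mathbf Z_p\times I^{p+1}\longrightarrow\F_d$$
with two coherent properties:
\begin{enumerate}
\item[(a)] setting the $j$-th coordinate equal to $o$ has the same effect as forgetting $Z_j$;
\item[(b)] on the face where the coordinates in a nonempty set $\sigma\subset[p]$ equal $\omega$, the distinguished copies of $\PP^d$ lift $h_p$ to $\W_{|\sigma|-1}$, compatibly with shrinking $\sigma$.
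\end{enumerate}

For a functor $D^\bullet$ from nonempty finite ordered sets and injections to spaces, let $\mathbf Z\otimes D^\bullet$ be the homotopy coend of the spaces $|\mathbf Z_p|\times D^p$. If every $D^p$ is contractible, then $\mathbf Z\otimes D^\bullet\to\big\||\mathbf Z_\bullet|\big\|$ is an equivalence. We use the cubes $|I|^{p+1}$, on which injections act by inserting $o$. We also use
$$D^p=\hocolim_{\emptyset\neq\sigma\subset[p]}\;|I|^{[p]\smallsetminus\sigma}\times\{\omega\}^\sigma\;\longrightarrow\;|I|^{p+1}.$$
This is contractible, since each face is contractible and the poset of faces has a least element.

By (a), the $h_p$ assemble to a map $h:\mathbf Z\otimes|I|^{\bullet+1}\to A$. Its restriction to the vertices $(o,\dots,o)$ is the augmentation, which is an equivalence by Lemma \ref{lem:centres}. So $h$ is an equivalence, and so is the composite
$$\mathbf Z\otimes D^\bullet\longrightarrow\mathbf Z\otimes|I|^{\bullet+1}\stackrel{h}{\longrightarrow}A .$$
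By (b), this composite factors through $\big\||\W_\bullet|\big\|\to A$. This gives the required section.
\end{proof}

\section{Spaces of Discs}\label{sec:discs}

Here we prove Claim \ref{claim:discs}. It is a form, for families and with an open condition, of the contractibility of the Ran space \cite[Section 3.4.1]{BD}. The translation into embedded discs follows \cite[Section 5.5]{Lu}. We need two tools.

\begin{theorem}[{\cite[Theorem A.3.1]{Lu}}]\label{thm:svk}
Let $\beta\mapsto U_\beta$ be an order-preserving map from a poset to the open subsets of a space $X$. Suppose that for every $x\in X$ the poset $\{\beta:x\in U_\beta\}$ is weakly contractible. Then $\hocolim_\beta U_\beta\to X$ is a weak equivalence.
\end{theorem}

\begin{lemma}[Beilinson--Drinfeld]\label{lem:semilattice}
A nonempty path connected space with a continuous, commutative, associative and idempotent product is weakly contractible.
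\end{lemma}

\begin{proof}
Choose a base point $a$, and let $\varphi$ be the endomorphism of $\pi_k$ induced by multiplication by $a$. Then $\varphi\circ\varphi=\varphi$. The product induces $(x,y)\mapsto\varphi(x)\varphi(y)$, so idempotence gives $x=\varphi(x)^2$. Applying $\varphi$ gives $\varphi(x)=\varphi(x)^2$. Thus $\varphi(x)=1$, and so $x=1$.
\end{proof}

\begin{defn}
A \emph{box} $\beta=(V,\Omega)$ consists of a nonempty open set $V\subset S$ and an open subset $\Omega\subset\Sigma|_V$ with the following properties.
\begin{enumerate}
\item[i.] For some $l\geq N$ there is a fibrewise oriented diffeomorphism $V\times\operatorname{int}(l\DD)\cong\Omega$. For $i\leq n$ it takes $(i,0)$ and the positive real direction to $p_i$ and the direction of $v_i$.
\item[ii.] For $s\in V$, every finite subset of $\Omega_s$ that contains the $p_i(s)$ and meets every component of $\Omega_s$ is admissible.
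\end{enumerate}
We put $(V,\Omega)\leq(V',\Omega')$ if $V\subset V'$, $\Omega\subset\Omega'$, and $\Omega_s$ meets every component of $\Omega'_s$ for all $s\in V$. A box \emph{surrounds} a set $L\subset\Sigma_s$ if $s\in V$, $L\subset\Omega_s$, and $L$ meets every component of $\Omega_s$.
\end{defn}

\begin{lemma}\label{lem:boxes}
Let $L\subset\Sigma_s$ be an admissible set with $k$ elements, or the image of an element of $E_k$. Then the poset of boxes surrounding $L$ is nonempty and directed downwards. The same holds for the boxes with exactly $k$ discs that surround $L$.
\end{lemma}

\begin{proof}
Near a compact subset of the fibre $\Sigma_s$, the map $\Sigma\to S$ is a product with fibrewise smooth trivialization. To see this, embed the family of curves locally in $S\times\PP^c$ and use the nearest point projection to the submanifold $\Sigma_s$.

Thicken $L$ slightly to $k$ disjoint discs and extend them over a small neighbourhood of $s$. Adjust the first $n$ discs by small translations and rotations so that they match $(p_i,v_i)$. Condition ii. for a box holds once the thickening and the neighbourhood are small enough, by Definition \ref{def:adm} ii. and iii. and compactness. Given finitely many boxes surrounding $L$, a sufficiently small box of this kind lies below all of them.
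\end{proof}

\begin{proof}[Proof of Claim \ref{claim:discs}]
For a box $\beta=(V_\beta,\Omega_\beta)$, let $E_k(\beta)\subset E_k$ and $\Conf_k(\beta)\subset\Conf_k$ be the open sets of elements surrounded by $\beta$.

For i., let $\beta$ range over the boxes with exactly $k$ discs. By Theorem \ref{thm:svk} and Lemma \ref{lem:boxes},
$$E_k\simeq\hocolim_\beta E_k(\beta),\qquad\Conf_k\simeq\hocolim_\beta\Conf_k(\beta).$$
Each map $E_k(\beta)\to\Conf_k(\beta)$ is a weak equivalence. Indeed, the space of embeddings of a disc in an open disc is equivalent to the space of nonzero tangent vectors, and it is contractible once the centre and the direction are fixed.

For ii., let $\beta$ range over all boxes. Again $E_k\simeq\hocolim_\beta E_k(\beta)$, and this is natural in $k\in\D$. Suppose $\beta$ has $l$ discs. A trivialization identifies $E_k(\beta)$ with the product of $V_\beta$ and the space of morphisms $k\to l$ with image in the interior. So $E_\bullet(\beta)\simeq V_\beta\times\D(-,l)$. The homotopy colimit of a representable functor is contractible, and therefore
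$$\hocolim_{\D^{op}}E_\bullet\simeq\hocolim_\beta V_\beta$$
over $S$. By Theorem \ref{thm:svk}, it remains to show that for each $s\in S$ the poset $\mathcal B_s=\{\beta:s\in V_\beta\}$ is weakly contractible.

Let $R$ be the space of admissible subsets of $\Sigma_s$, with the Hausdorff topology. Union is a continuous, commutative, associative and idempotent product on $R$. An admissible set $T$ meets every component of $\Sigma_s$. So any point can be added to $T$ along a path $T\cup\{c(t)\}$ with $c(0)\in T$, and two admissible sets can both be joined to their union. Hence $R$ is path connected, and it is weakly contractible by Lemma \ref{lem:semilattice}.

For $\beta\in\mathcal B_s$, let $R(\beta)\subset R$ be the open set of elements surrounded by $\beta$. It is nonempty and closed under union, and the same argument inside $(\Omega_\beta)_s$ shows that it is weakly contractible. By Theorem \ref{thm:svk} and Lemma \ref{lem:boxes},
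$$B\mathcal B_s\simeq\hocolim_{\beta\in\mathcal B_s}R(\beta)\simeq R\simeq * .$$
This proves the claim, and with it Theorem \ref{thm:curves}.
\end{proof}

\end{document}
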